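\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TF}{\mathrm{TF}}
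\newcommand{\KK}{\mathsf{K}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{Chromatic redshift for higher topological cyclic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $n$-fold iterated topological Hochschild homology of a commutative ring
spectrum $A$ carries an action of the $n$-torus. When $A$ is nonzero,
connective and $p$-complete, we prove that the homotopy fixed points and the
generalized Tate construction of this action have chromatic height exactly $n$
more than that of $A$. It follows that the $n$th higher topological cyclic
homology raises height by at least $n$, and that the iterated trace detects
the top height of iterated algebraic K-theory. This establishes the higher
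redshift anticipated by Brun, Carlsson, Douglas, Dundas and Rognes, for all
$n$, all heights and all primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}

Topological cyclic homology is assembled from the circle action on
topological Hochschild homology. For a commutative ring spectrum, $\THH$ can
be iterated, and the $n$-fold iterate carries an action of the torus $\TT^n$.
Brun--Carlsson--Dundas \cite{BCD} and Carlsson--Douglas--Dundas \cite{CDD}
used this action to define higher versions of $\TC$. Later,
Ayala--Mazel-Gee--Rozenblyum described genuine equivariant spectra and
cyclotomic spectra by means of the \emph{generalized Tate construction}, and
suggested it as a tool for building such higher theories \cite[\S0.6]{AMR}.

The reason for wanting higher $\TC$ is chromatic. One circle raises chromatic
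height by one, and the expectation has been that $n$ circles raise it by $n$
\cite{BCD,CDD,Rog}. We call this \emph{higher redshift}. It does not follow
by iterating the case $n=1$, because $\THH$ does not commute with homotopy
fixed points. Nor does it follow from redshift for iterated K-theory
\cite{Yuan,BSY}, because a ring map can only lower height. The strongest
evidence known to us is a theorem of Veen \cite{Veen}, which detects the first
power of $v_{n-1}$ for the ring $\FF_p$ when $n\le p$ and $p\ge5$.

In this paper we prove higher redshift for all connective $p$-complete
commutative ring spectra (Theorem~\ref{thmA}). The proof does not compute
iterated $\THH$. It constructs an equivariant map from iterated $\THH$ to a
ring with even homotopy groups, in which the classes $v_j$ can be read off to
first order.

\subsection{Iterated $\THH$ and its fixed points}

Fix a prime $p$. For a commutative ring spectrum $A$, we write
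\[
\Lambda_nA:=\TT^n\otimes A\simeq\THH(\cdots\THH(A)\cdots)
\]
for the tensor of $A$ with the torus in commutative ring spectra. This is the
free commutative ring spectrum with $\TT^n$-action on $A$.

For a spectrum $X$ with $\TT^n$-action, the generalized Tate construction of
\cite[\S2.1]{AMR} is the geometric fixed point spectrum of the associated
Borel-complete $\TT^n$-spectrum. Explicitly,
\[
X^{\tau\TT^n}\simeq\colim_V\,(S^V\otimes X)^{h\TT^n},
\]
where $V$ runs over the representations with $V^{\TT^n}=0$. If $X$ is a
commutative ring spectrum with $\TT^n$-action, then
$X^{h\TT^n}\to X^{\tau\TT^n}$ is a map of commutative ring spectra. It factors
through the usual Tate construction.

The \emph{height} of a commutative ring spectrum $R$ is
\[
\hgt(R):=\sup\{m\ge0: K(m)\otimes R\ne0\},
\]
where $K(m)$ is Morava K-theory, $K(0)=\QQ$, and the supremum of the empty set
is $-1$. For example, $\FF_p$, $\ZZ_p$ and $\mathrm{ku}_p$ have heights $-1$,
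$0$ and $1$. A ring map $R\to R'$ forces $\hgt(R)\ge\hgt(R')$.

\subsection{Higher redshift}

Our main result reads as follows.

\begin{maintheorem}[Higher redshift (Proposition~\ref{prop.upper} and
Theorem~\ref{thm.lower})]\label{thmA}
Let $A$ be a nonzero connective $p$-complete commutative ring spectrum, and
let $n\ge1$. Then
\[
\hgt\big((\Lambda_nA)^{h\TT^n}\big)
=\hgt\big((\Lambda_nA)^{\tau\TT^n}\big)
=\hgt(A)+n .
\]
\end{maintheorem}

\begin{remark}
Neither connectivity nor completeness can be dropped. If $A=\QQ$ or
$A=\mathrm{KU}_p$, then $\Lambda_nA$ is $E(h)$-local for $h=\hgt(A)$, and so
are its homotopy fixed points.
\end{remark}

Write $\KK^{(n)}$ for $n$-fold iterated algebraic K-theory. The higher
theories $\TF^{(n)}$ and $\TC^{(n)}$ of \cite{BCD,CDD} depend on a monoid of
isogenies of $\TT^n$. We allow any monoid that contains multiplication by $p$.

\begin{maincor}[Higher $\TC$ and the iterated trace]\label{corB}
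Let $A$ be as in Theorem~\ref{thmA}, of finite height $h$.
\begin{enumerate}
\item The spectra $\TF^{(n)}(A)$ and $\TC^{(n)}(A)$ are not $K(h+n)$-acyclic.
\item The iterated trace $\KK^{(n)}(A)\to(\Lambda_nA)^{h\TT^n}$ is nonzero on
$K(h+n)$-homology. Every commutative ring spectrum through which it factors
multiplicatively has height exactly $h+n$.
\end{enumerate}
\end{maincor}

The increase in height is accounted for entirely by the dimension of the group
that acts.

\begin{maincor}[Fixed points of subgroups]\label{corC}
Let $A$ be as in Theorem~\ref{thmA}. For every closed subgroup $H\le\TT^n$,
\[
\hgt\big((\Lambda_nA)^{hH}\big)=\hgt(A)+\dim H .
\]
\end{maincor}

\subsection{An even approach to iterated $\THH$}

Suppose that $B$ is an even commutative $\MU$-algebra with $\TT^n$-action.
Then $\pi_*B^{h\TT^n}$ is a deformation of $\pi_*B$ with parameters
$t_1,\dots,t_n$. A class $v_j$ that vanishes in $B$ has an expansion
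\[
v_j=t_1\,\sigma_1^2v_j+\dots+t_n\,\sigma_n^2v_j+(\text{higher order terms}).
\]
Take $A=\FF_p$. Up to units, one expects $\sigma_i^2v_j$ to be $\mu_i^{p^j}$,
where $\mu_i$ is the B\"okstedt class of the $i$th circle. The linear terms of
$v_0,\dots,v_{n-1}$ then form a Moore matrix. Where its determinant is
invertible, these classes are coordinates on the deformation, and so $v_{n-1}$
cannot be nilpotent modulo its predecessors.

Two things stand between this picture and a proof.

First, $\Lambda_nA$ is far from even. In \S\ref{sec.even} we construct an even
ring $B$ under it in which the Moore determinants are not nilpotent
(Theorem~\ref{thm.even}). We add one circle at a time. At each stage we take
$\THH$ relative to a new base, which maps to the \emph{homotopy fixed points}
of the previous stage.

Second, the chromatic Nullstellensatz reduces a general $A$ to the connective
cover of a Lubin--Tate theory, but there $v_0,v_1,v_2$ is not a regular
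sequence once the height is at least $2$. In \S\ref{sec.leading} we handle
this by a weighted deformation to the normal cone.

\subsection{Miscellaneous remarks}

\begin{remark}
Veen \cite{Veen} computes $\pi_*\Lambda_n\FF_p$ for $n\le p$ and $p\ge5$. He
deduces that $v_{n-1}$ is nonzero in the connective Morava K-theory
$k(n-1)_*\big((\Lambda_n\FF_p)^{h\TT^n}\big)$, where it is detected by what he
calls the Rognes class. The linear forms above are versions of these classes.
Theorem~\ref{thmA} shows that \emph{every power} of $v_{n-1}$ is nonzero, for
all $n$ and $p$.
\end{remark}

\begin{remark}
Our methods build on the following work.
\begin{enumerate}
\item Hahn--Wilson \cite{HW} prove redshift for $\mathrm{BP}\langle h\rangle$
by detecting $v_{h+1}$ as $t\,\sigma^2v_{h+1}$ in the homotopy fixed points of
$\THH$ relative to $\MU$. Their argument is the model for ours, and
Lemma~\ref{lem.bokstedt} is a variant of their computation.
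\item Hahn--Raksit--Wilson \cite{HRW} make relative $\THH$ even by combining a
quasi-lci hypothesis with bases built from Wilson spaces. We use their idea at
each stage of our induction.
\item The reduction to Lubin--Tate theories is the chromatic Nullstellensatz
of Burklund--Schlank--Yuan \cite{BSY}. That paper, building on \cite{Yuan},
proves that K-theory raises the height of commutative ring spectra. The
homotopy fixed point case of Theorem~\ref{thmA} for $n=1$ and $\hgt(A)\ge1$
can be deduced from it by trace methods.
\item The upper bound in Theorem~\ref{thmA} is a direct consequence of the
purity theorem \cite{LMMT,CMNN}.
\end{enumerate}
The new content is the lower bound for $n\ge2$.
\end{remark}

\begin{remark}
We measure redshift by height, and we prove no finiteness statement of
Lichtenbaum--Quillen type. For $\TC^{(n)}$ with respect to an arbitrary monoid
of isogenies we prove only the lower bound. We do not treat the analogous
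question for nonabelian compact Lie groups, raised in \cite{Rog}.
\end{remark}

\subsection{Outline}

\begin{itemize}
\item In \S\ref{sec.even} we construct the even approximation to iterated
$\THH$.
\item In \S\ref{sec.leading} we explain how to bound height from below using
only leading terms. This section is independent of \S\ref{sec.even}.
\item In \S\ref{sec.main} we prove Theorem~\ref{thmA} and its corollaries.
\end{itemize}

\subsection{Notation and conventions}

\begin{enumerate}
\item ``Commutative'' means $\mathbb{E}_\infty$. We write $R_*=\pi_*R$, and we
call $R$ \emph{even} if $R_*$ vanishes in odd degrees. Discrete rings are
identified with their Eilenberg--Mac\,Lane spectra. A map of commutative ring
spectra from a connective ring to a discrete one is determined by its effect
on $\pi_0$.
\item Group actions are homotopy-coherent (Borel) actions. An action on an
$S$-algebra is by $S$-algebra maps.
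\item Evenly graded rings are treated as ordinary commutative rings when we
speak of flatness or of the cotangent complex $\LL$. A sequence is
\emph{regular} if each term is a nonzerodivisor modulo the preceding ones.
Nonvanishing of the quotient is always stated separately.
\item We let $v_j\in\MU_{2p^j-2}$ be the coefficient of $z^{p^j}$ in the
$p$-series $[p](z)$ of the universal formal group law. Thus $v_0=p$, and
\begin{equation}\label{eq.pseries}
[p](z)\equiv v_mz^{p^m}\pmod{v_0,\dots,v_{m-1},\,z^{p^m+1}} .
\end{equation}
If $I$ is the kernel of $\MU_*\to\FF_p$, then each $v_j$ is nonzero in
$I/I^2$.
\end{enumerate}

\section{Even rings with torus action}\label{sec.even}

In this section we construct the even approximation to iterated $\THH$. In
\S\ref{ssec.rel} we study a class of even rings that is stable under relative
$\THH$. In \S\ref{ssec.sigma} we identify the first-order behavior of the
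classes $v_j$ over a field. In \S\ref{ssec.base} we show how to enlarge a base
ring equivariantly. These results are assembled in \S\ref{ssec.approx}.

\subsection{Relative $\THH$}\label{ssec.rel}

\begin{definition}
A homomorphism $R\to R'$ of commutative rings is
\begin{itemize}
\item \emph{Laurent} if $R'$ is obtained from $R$ by adjoining a set of
polynomial variables and inverting some of them;
\item \emph{quasi-lci} if $H_i(\LL_{R'/R}\otimes^L_{R'}N)=0$ for all
$R'$-modules $N$ and all $i\ge2$.
\end{itemize}
Both classes are closed under composition. The cotangent complex of a Laurent
homomorphism is a free module in degree $0$.
\end{definition}

\begin{definition}
A \emph{presentation} is a map $S\to C$ of connective even commutative
$\MU$-algebras such that
\begin{itemize}
\item $S_*$ is Laurent over $\MU_*$,
\item $C_*$ is a $\ZZ_{(p)}$-algebra that is quasi-lci over $\ZZ$, and
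\item $S_*\to C_*$ is surjective.
\end{itemize}
A morphism of presentations is a commutative square of commutative
$\MU$-algebras.
\end{definition}

\begin{lemma}\label{lem.hkr}
Let $S\to C$ be a presentation, let $J$ be the kernel of $S_*\to C_*$, and put
$B=\THH(C/S)$.
\begin{enumerate}
\item The $C_*$-module $J/J^2$ is flat, and $\LL_{C_*/S_*}\simeq J/J^2[1]$.
\item The ring $B$ is connective and even, with $B_0=C_0$. The ring $B_*$ has
a natural exhaustive multiplicative filtration
$C_*=\Fil_0\subset\Fil_1\subset\cdots$ whose associated graded is the divided
power algebra $\Gamma_{C_*}(J/J^2)$. Here $J/J^2=\gr_1$, with its degrees
raised by $2$.
\item The ring $B_*$ is flat and quasi-lci over $C_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The transitivity triangle for $\ZZ\to S_*\to C_*$ shows that $S_*\to C_*$
is quasi-lci. It is also surjective, so its cotangent complex has $H_0=0$ and
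$H_1=J/J^2$. The claim follows.

(2) Filter $S$ and $C$ by their Whitehead towers. This gives a natural,
multiplicative, first quadrant spectral sequence
\[
\HH_*(C_*/S_*)\Longrightarrow B_*
\]
whose input is derived Hochschild homology. The Hochschild--Kostant--Rosenberg
filtration on the input has graded pieces $(\bigwedge^i\LL_{C_*/S_*})[i]$; see
\cite[\S2.2]{BMS}. By (1), these are $\Gamma^i(J/J^2)[2i]$. So the input is
the algebra $\Gamma_{C_*}(J/J^2)$, with $\Gamma^i$ in homological degree $2i$.
It lies in even total degrees, and the spectral sequence collapses.

(3) Divided powers of a flat module are flat, so $B_*$ is flat by (2).

We next claim that $\Gamma_{C_*}(M)$ is quasi-lci over $C_*$ for any flat
module $M$. By Lazard's theorem, base change and tensor products, it suffices
to treat the divided power algebra on one generator over $\ZZ_{(p)}$. This has
the form
\[
\ZZ_{(p)}[y_0,y_1,\dots]\big/\big(y_i^p-p\,\epsilon_i\,y_{i+1}:i\ge0\big)
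\]
for units $\epsilon_i$. It is a filtered colimit of complete intersections,
which proves the claim.

Now let $N$ be a $B_*$-module, filtered by $\Fil_iN=N$ for all $i\ge0$. Then
$\LL_{B_*/C_*}\otimes^L_{B_*}N$ has an exhaustive $\NN$-indexed filtration
with associated graded $\LL_{\gr B_*/C_*}\otimes^L_{\gr B_*}\gr N$. The latter
has no homology above degree $1$, so neither does the former.
\end{proof}

The next lemma says that no information is lost when the presentation is
enlarged.

\begin{lemma}\label{lem.pure}
Let $(S\to C)\to(S'\to C')$ be a morphism of presentations such that $S'_*$ is
Laurent over $S_*$ and $C'_*$ is quasi-lci over $C_*$. Then for every
$C'_*$-module $N$, the map
\[
\pi_*\THH(C/S)\otimes_{C_*}N\longrightarrow\pi_*\THH(C'/S')\otimes_{C'_*}N
\]
is injective.
\end{lemma}

\begin{proof}
Let $J$ and $J'$ be the two kernels. The map $J/J^2\otimes N\to
J'/J'^2\otimes N$ is the composite
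\[
H_1(\LL_{C_*/S_*}\otimes^LN)\longrightarrow
H_1(\LL_{C'_*/S_*}\otimes^LN)\longrightarrow
H_1(\LL_{C'_*/S'_*}\otimes^LN).
\]
The kernel of the first map is a quotient of
$H_2(\LL_{C'_*/C_*}\otimes^LN)=0$. The kernel of the second is a quotient of
$H_1(\LL_{S'_*/S_*}\otimes^LN)=0$.

So $J/J^2\otimes_{C_*}C'_*\to J'/J'^2$ is universally injective, and hence is
a filtered colimit of split injections. The same is then true of the induced
map on divided power algebras. The filtrations of Lemma~\ref{lem.hkr} have
flat graded pieces, so they remain filtrations after tensoring with $N$. We
have just seen that the map in question is injective on associated gradeds.
\end{proof}

\subsection{The double suspension}\label{ssec.sigma}

\begin{observation}\label{obs.even}
Let $B$ be an even commutative $\MU$-algebra with $\TT^n$-action, and put
$F=B^{h\TT^n}$. The homotopy fixed point spectral sequence collapses, so $F$
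is even. The Euler classes $t_1,\dots,t_n\in F_{-2}$ of the coordinate
characters form a regular sequence, $F_*/(t)=B_*$, and $F_*$ is $(t)$-adically
complete in each degree. Here $(t)=(t_1,\dots,t_n)$.

A character $\chi\in\ZZ^n$ has an Euler class $e_\chi\in F_{-2}$. These
classes satisfy
\[
e_\chi\equiv\chi_1t_1+\dots+\chi_nt_n\pmod{(t)^2},\qquad
e_{p\chi}=[p](e_\chi).
\]
By the Thom isomorphism, $B^{\tau\TT^n}\simeq F[e_\chi^{-1}:\chi\ne0]$.
\end{observation}

\begin{construction}\label{con.sigma}
Suppose in addition that $B$ is an $S$-algebra with $\TT^n$-action, for a
commutative $\MU$-algebra $S$. Then $F$ is an $S$-algebra. If $x\in S_d$ maps
to zero in $B_*$, there are unique elements $\sigma_i^2x\in B_{d+2}$ such that
\begin{equation}\label{eq.sigma}
x\equiv t_1\,\sigma_1^2x+\dots+t_n\,\sigma_n^2x\pmod{(t)^2}
\end{equation}
in $F_*$. When $n=1$ we write $\sigma^2x$. These elements have the following
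properties.
\begin{itemize}
\item They are natural in $S$ and $B$.
\item The element $\sigma^2_ix$ depends only on the action of the $i$th
circle. Indeed, restriction to that circle kills the other $t_k$.
\item The operation $\sigma_i^2$ is $S_*$-linear. In particular, it vanishes
on the square of the kernel of $S_*\to B_*$.
\end{itemize}
\end{construction}

\begin{observation}\label{obs.hw}
Let $S\to C$ be a presentation with kernel $J$, and take $B=\THH(C/S)$. By
\cite[Lemma A.4.1]{HW}, the element $\sigma^2x$ is, up to sign, the usual
double suspension of $x\in J$. That is, it is the image under
$\Sigma(C\otimes_SC)\to\THH(C/S)$ of the class in $\pi_{d+1}(C\otimes_SC)$
determined by the two nullhomotopies of $x$. It is therefore represented in
the spectral sequence of Lemma~\ref{lem.hkr} by
$\pm x\in J/J^2=\HH_2(C_*/S_*)$. In particular, $\sigma^2x\ne0$ whenever
$x\notin J^2$.
\end{observation}

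\begin{lemma}\label{lem.bokstedt}
There are constants $c_0,c_1,\ldots\in\FF_p^\times$ with the following
property. For every presentation $S\to L$ of a field $L$ of characteristic
$p$, the ring $\pi_*\THH(L/S)$ contains a polynomial ring $L[\mu]$ with
$|\mu|=2$, and
\[
\sigma^2v_j=c_j\,\mu^{p^j}\qquad\text{for all }j\ge0 .
\]
\end{lemma}

\begin{proof}
The field $L$ is a filtered colimit of smooth $\FF_p$-algebras. So
Lemma~\ref{lem.pure} applies to the morphism $(\MU\to\FF_p)\to(S\to L)$, and
it suffices to treat the presentation $\MU\to\FF_p$.

By B\"okstedt periodicity \cite[\S IV.4]{NS}, we have
$\pi_*\THH(\FF_p)=\FF_p[\mu]$ with $|\mu|=2$. Hence $\MU\otimes\THH(\FF_p)$ is
an even commutative $\MU$-algebra with $\TT$-action, and its homotopy ring is
$\pi_*(\MU\otimes\FF_p)[\mu]$. The formal group law over this ring is
isomorphic to the additive one, so every $v_j$ maps to zero. Thus
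$\sigma^2v_j$ is defined in this ring.

Consider the equivariant map of $\MU$-algebras
\[
\MU\otimes\THH(\FF_p)\longrightarrow\THH(\FF_p/\MU).
\]
Its restriction to $\MU\otimes\FF_p$ factors through $\FF_p$. So its image on
homotopy groups is generated by the image of $\mu$. By naturality,
$\sigma^2v_j=c_j\mu^{p^j}$ in the target, for some $c_j\in\FF_p$. This class
is nonzero by Observation~\ref{obs.hw}. It follows that every $c_j$ is nonzero
and that $\mu$ is not nilpotent in the target.
\end{proof}

\subsection{Enlarging the base}\label{ssec.base}

We use Wilson's theorem \cite{Wil,RW}: for $d\ge0$, the integral homology of
the base point component of $\Omega^\infty\Sigma^{2d}\MU$ is a polynomial ring
on classes of even degree.

\begin{lemma}\label{lem.wilson}
Let $S$ be a connective even commutative $\MU$-algebra, and let $k\ge0$. Let
$B$ be a connective even commutative $S$-algebra with $\TT^k$-action such that
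$B_0$ is a local ring. Then the map $S\to B^{h\TT^k}$ extends over a
connective even commutative $S$-algebra $S'$ such that $S'_*$ is Laurent over
$S_*$ and $S'_*\to B_*$ is surjective.
\end{lemma}

\begin{proof}
Put $F=B^{h\TT^k}$. By Observation~\ref{obs.even}, the map $F_*\to B_*$ is
surjective, and any lift to $F_0$ of a unit of $B_0$ is a unit. The local ring
$B_0$ is generated by its units. So we can choose classes
$x_\alpha\in\pi_{2d_\alpha}\mathrm{gl}_1(F)$, with $d_\alpha\ge0$, whose images
generate the ring $B_*$.

The spectrum $\MU$ has only even cells, and $\mathrm{gl}_1(F)$ has only even
homotopy groups. Hence each $x_\alpha$ extends over $\Sigma^{2d_\alpha}\MU$.
We obtain a map of spectra
\[
W:=\bigoplus_\alpha\Sigma^{2d_\alpha}\MU\longrightarrow\mathrm{gl}_1(F).
\]
By adjunction this gives a map of commutative ring spectra
$\Sigma^\infty_+\Omega^\infty W\to F$ whose image on homotopy groups contains
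every $x_\alpha$.

Put $S'=S\otimes\Sigma^\infty_+\Omega^\infty W$. By Wilson's theorem,
$H_*(\Omega^\infty W;\ZZ)$ is Laurent over $\ZZ$ on classes of even degree.
The inverted variables are a basis of $\pi_0W$. The Atiyah--Hirzebruch
spectral sequence for $S'_*$ therefore collapses, and $S'_*$ is Laurent over
$S_*$.
\end{proof}

\subsection{The even approximation}\label{ssec.approx}

\begin{definition}
A \emph{test ring} is a connective even commutative $\MU$-algebra $E$ such
that $E_*$ is quasi-lci over $\ZZ$ and $E_0$ is a local ring whose residue
field has characteristic $p$. We denote this residue field by $L$.
\end{definition}

\begin{theorem}\label{thm.even}
Let $E$ be a test ring and let $n\ge1$. There exist a presentation $S\to E$,
an even commutative $S$-algebra $B$ with $\TT^n$-action, and a nonequivariant
map of commutative $S$-algebras $E\to B$ with the following properties.
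\begin{enumerate}
\item The ring $B_*$ is flat over $E_*$.
\item Let $J\subset\mm\subset S_*$ be the kernels of the maps to $E_*$ and to
$L$. For $j$ in a finite subset of $\NN$, let $x_j\in J$ be a homogeneous
element congruent to $v_j$ modulo $\mm^2$. Let $P(y_{ij})$ be a polynomial
with integer coefficients such that
\[
P\big(c_j\mu_i^{p^j}\big)\ne0\quad\text{in }\FF_p[\mu_1,\dots,\mu_n].
\]
Then $P(\sigma_i^2x_j)$ is not nilpotent in $B_*\otimes_{E_*}L$.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct presentations $S^{(k)}\to B^{(k)}$ by induction on $k$. The
$S^{(k)}$-algebra $B^{(k)}$ will carry a $\TT^k$-action, its homotopy ring
will be flat and quasi-lci over $E_*$, and its $\pi_0$ will be $E_0$.

Put $B^{(0)}=E$. Let $S=S^{(0)}$ be given by Lemma~\ref{lem.wilson}, starting
from $\MU$. Given the $k$th presentation, put
\[
B^{(k+1)}:=\THH\big(B^{(k)}/S^{(k)}\big).
\]
This is an $S^{(k)}$-algebra with an action of $\TT^k\times\TT$. The first
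factor acts by functoriality and the second by rotation. The unit map
$B^{(k)}\to B^{(k+1)}$ is $\TT^k$-equivariant.

By Lemma~\ref{lem.hkr}, the ring $B^{(k+1)}$ is connective and even with
$\pi_0=E_0$, and its homotopy ring is flat and quasi-lci over $B_*^{(k)}$. So
Lemma~\ref{lem.wilson} provides $S^{(k+1)}$, whose homotopy ring is Laurent
over $S_*^{(k)}$. This completes the induction. We set $B=B^{(n)}$, and (1)
holds.

For $1\le i\le n$, consider the map of $S$-algebras
\[
\varphi_i\colon\THH(E/S)\longrightarrow
\THH\big(B^{(i-1)}/S^{(i-1)}\big)=B^{(i)}\longrightarrow B .
\]
It extends $E\to B$ and is equivariant for the $i$th circle. So
$\varphi_i(\sigma^2x)=\sigma_i^2x$ for all $x\in J$.

Put
\[
Q=\pi_*\THH(E/S)\otimes_{E_*}L,\qquad D^{(k)}=B_*^{(k)}\otimes_{E_*}L .
\]
Apply Lemma~\ref{lem.pure} to the morphism $(S\to E)\to(S^{(k)}\to B^{(k)})$
and the module $N=D^{(k)}$. It says that the map
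$D^{(k)}\otimes_LQ\to D^{(k+1)}$ is injective. By induction, the maps
$\varphi_1,\dots,\varphi_n$ define an injective ring homomorphism
\begin{equation}\label{eq.inj}
Q^{\otimes_Ln}\hookrightarrow B_*\otimes_{E_*}L .
\end{equation}
The element $P(\sigma_i^2x_j)$ is the image of the element
$P'\in Q^{\otimes n}$ obtained by substituting for $y_{ij}$ the class
$\sigma^2x_j$ in the $i$th tensor factor. It remains to show that $P'$ is not
nilpotent.

The composite $S\to E\to L$ is a presentation with kernel $\mm$. It gives a
ring homomorphism $Q\to\pi_*\THH(L/S)$. In the target, $\sigma^2$ vanishes on
$\mm^2$. So by Lemma~\ref{lem.bokstedt}, this homomorphism sends $\sigma^2x_j$
to $\sigma^2v_j=c_j\mu^{p^j}$. Therefore $P'$ maps to the nonzero element
$P(c_j\mu_i^{p^j})$ of the subring
\[
L[\mu_1,\dots,\mu_n]\subset\big(\pi_*\THH(L/S)\big)^{\otimes_Ln}.
\]
This subring is a domain, so $P'$ is not nilpotent.
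\end{proof}

\section{Height from leading terms}\label{sec.leading}

In this section we give a method for bounding the height of an even ring from
below. In \S\ref{ssec.module} we reduce the problem to constructing a suitable
module. In \S\ref{ssec.rees} we construct such modules from a condition on
leading terms.

\subsection{A criterion in terms of modules}\label{ssec.module}

\begin{lemma}\label{lem.module}
Let $R$ be a $p$-local commutative $\MU$-algebra and let $m\ge0$. Suppose that
there is a nonzero $R$-module $M$ such that $v_0,\dots,v_{m-1}$ act by zero on
$\pi_*M$ and $v_m$ acts invertibly. Then $K(m)\otimes R\ne0$.
\end{lemma}

\begin{proof}
Put $Y=\MU_{(p)}/(v_0,\dots,v_{m-1})[v_m^{-1}]$.

Suppose that an element acts nilpotently on the homotopy groups of a nonzero
module. Then its cofiber on that module is nonzero. Moreover, nilpotence and
invertibility of the actions of other elements pass to the cofiber. Applying
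this $m$ times shows that $M\otimes_\MU Y\ne0$.

This relative tensor product is a colimit of the spectra
$M\otimes\MU^{\otimes k}\otimes Y$, so $M\otimes Y\ne0$. The spectrum $Y$ is
Bousfield equivalent to $K(m)$ \cite[Theorem 2.1]{Rav}. Hence
$K(m)\otimes M\ne0$. Finally, $M$ is a retract of $R\otimes M$.
\end{proof}

\subsection{Deformation to the normal cone}\label{ssec.rees}

\begin{definition}\label{def.leading}
Let $F$ be an even commutative $\MU$-algebra. Let $y_1,\dots,y_r$ be a regular
sequence of homogeneous elements of $F_*$, and assign to each $y_k$ a positive
integer \emph{weight} $w_k$. Put $D=F_*/(y_1,\dots,y_r)$, and let
$D[Y]=D[Y_1,\dots,Y_r]$ with $|Y_k|=|y_k|$.

We say that a homogeneous element $x\in F_*$ \emph{has leading form
$f\in D[Y]$ in weight $N$} if it can be written as a finite homogeneous sum
$x=\sum_\alpha x_\alpha y^\alpha$, over monomials of weight $w(\alpha)\ge N$,
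in such a way that
\[
f=\sum_{w(\alpha)=N}\bar x_\alpha Y^\alpha .
\]
\end{definition}

\begin{prop}\label{prop.rees}
In the situation of Definition~\ref{def.leading}, let $g\in D[Y]$ be
homogeneous. Suppose that $z_1,\dots,z_k\in F_*$ have leading forms that
constitute a regular sequence in $D[Y][g^{-1}]$, with quotient $D'$. Then
there are a graded $F_*$-algebra $O$, an element $\lambda\in O_0$, and an
$F$-module $M$ with $\pi_*M\cong O[\lambda^{-1}]$, such that the following
hold.
\begin{enumerate}
\item The element $\lambda$ is a nonzerodivisor, $O$ is $\lambda$-adically
complete in each degree, and $O/\lambda\cong D'$.
\item The elements $z_1,\dots,z_k$ map to zero in $O$.
\item If $x\in F_*$ has leading form $f$ in weight $N$, then its image in $O$
is $\lambda^N$ times a lift of the class of $f$ in $D'$.
\end{enumerate}
\end{prop}

\begin{proof}
For each integer $d$ there is a commutative $\MU$-algebra with homotopy ring
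$\MU_*[s]$, where $|s|=2d$. For $d=0$, take $\MU\otimes\Sigma^\infty_+\NN$.
For $d\ne0$, take the Thom spectrum over the union of components
$d\NN\times BU\subset\ZZ\times BU$. Tensoring over $\MU$ with such algebras
gives a commutative $F$-algebra $F'$ with
\[
F'_*=F_*[\lambda,Y_1,\dots,Y_r],\qquad|\lambda|=0 .
\]

Put $\rho_i=y_i-\lambda^{w_i}Y_i$. The sequence $\lambda,\rho_1,\dots,\rho_r$
is regular in $F'_*$, with quotient $D[Y]$. For $x$ as in
Definition~\ref{def.leading}, put
\[
\tilde x=\sum_\alpha x_\alpha\,\lambda^{w(\alpha)-N}\,Y^\alpha .
\]
Then $\tilde x$ lifts $f$, and
\begin{equation}\label{eq.tilde}
x\equiv\lambda^N\tilde x\pm0\pmod{\rho_1,\dots,\rho_r}.
\end{equation}

Choose a homogeneous lift $\tilde g\in F'_*$ of $g$. Let $X$ be the
$F'$-module obtained from $F'[\tilde g^{-1}]$ by successively coning off
$\rho_1,\dots,\rho_r,\tilde z_1,\dots,\tilde z_k$. By hypothesis, the sequence
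\[
\lambda,\ \rho_1,\dots,\rho_r,\ \tilde z_1,\dots,\tilde z_k
\]
is regular in $F'_*[\tilde g^{-1}]$. So $\pi_*(X/\lambda)=D'$, which is even.
By induction on $a$, each $X/\lambda^a$ is even, and there are short exact
sequences
\[
0\longrightarrow\pi_*(X/\lambda^a)\xrightarrow{\ \lambda\ }
\pi_*(X/\lambda^{a+1})\longrightarrow D'\longrightarrow0 .
\]

It follows that $\pi_*(X/\lambda^a)$ is generated as an
$F'_*[\tilde g^{-1}]$-module by the image of $1$. It is therefore a quotient
ring of $F'_*[\tilde g^{-1}]$, in which the $\rho_i$ and the $\tilde z_i$
vanish. The transition maps between these rings are surjective. Put
\[
O=\lim_a\pi_*(X/\lambda^a),\qquad
M=\big(\lim_aX/\lambda^a\big)[\lambda^{-1}].
\]
Then $\pi_*M\cong O[\lambda^{-1}]$. Property (1) follows from the exact
sequences, and (2) and (3) follow from \eqref{eq.tilde}.
\end{proof}

\begin{observation}\label{obs.units}
By completeness, every homogeneous lift to $O$ of a unit of $D'$ is a unit.
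Also, $M\ne0$ as soon as $D'\ne0$.
\end{observation}

\section{The higher redshift theorem}\label{sec.main}

In this section we prove our main results. The upper bound is established in
\S\ref{ssec.upper}. In \S\ref{ssec.test} we map an arbitrary ring to a test
ring and discuss two examples. The lower bound is proved in
\S\ref{ssec.lower}, and \S\ref{ssec.cons} deduces the statements of the
introduction.

\subsection{The upper bound}\label{ssec.upper}

We use two results.
\begin{itemize}
\item A ring spectrum is $K(m)$-acyclic if and only if it is $T(m)$-acyclic
\cite[Lemma 2.3]{LMMT}.
\item For a $p$-local ring spectrum $R$ and $m\ge1$, the purity theorem
\cite{LMMT,CMNN} gives an equivalence
$L_{T(m)}\KK(R)\simeq L_{T(m)}\KK(L_{T(m)\oplus T(m-1)}R)$.
\end{itemize}
Together they imply that $\hgt\KK(R)\le\hgt(R)+1$ for every $p$-local
commutative ring spectrum $R$.

\begin{prop}\label{prop.upper}
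Let $A$ be a $p$-local commutative ring spectrum. There is a map of
commutative ring spectra $\KK^{(n)}(A)\to(\Lambda_nA)^{h\TT^n}$, the iterated
trace. Its source and its target both have height at most $\hgt(A)+n$.
\end{prop}

\begin{proof}
Put $R_k=(\Lambda_kA)^{h\TT^k}$. The map $R_k\to\Lambda_kA$ is equivariant for
the trivial action on its source. Applying $\THH$ and taking homotopy fixed
points gives a map $\THH(R_k)^{h\TT}\to R_{k+1}$. Composing with the
multiplicative trace \cite{BGT} gives a map of commutative ring spectra
$\KK(R_k)\to R_{k+1}$. These maps compose to the iterated trace.

Purity gives $\hgt(R_{k+1})\le\hgt\KK(R_k)\le\hgt(R_k)+1$. The same theorem
bounds the height of $\KK^{(n)}(A)$, because $T(m)$-local K-theory is
unchanged by $p$-localizing the ring.
\end{proof}

\subsection{Test rings}\label{ssec.test}

\begin{lemma}\label{lem.test}
Let $A$ be a nonzero connective $p$-complete commutative ring spectrum. Let
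$h\ge-1$, and if $h\ge0$ assume that $K(h)\otimes A\ne0$. Then there is a map
of commutative ring spectra from $A$ to a test ring $E$ of the following form.
\begin{itemize}
\item If $h=-1$, then $E$ is a field.
\item If $h=0$, then $E$ is discrete and $p$-torsion-free.
\item If $h\ge1$, then $E_*=E_0[u]$ with $|u|=2$. The elements
$u_j=v_ju^{1-p^j}\in E_0$, for $0\le j<h$, form a regular sequence that
generates the maximal ideal. Moreover $v_h=cu^{p^h-1}$ for a unit $c\in E_0$.
\end{itemize}
\end{lemma}

\begin{proof}
The ring $A_0$ is nonzero and derived $p$-complete, so $p$ lies in all of its
maximal ideals. For $h=-1$, take any residue field at a maximal ideal.

For $h=0$, the element $p$ is not nilpotent in $A_0$. Choose a prime
$\mathfrak q$ not containing $p$, and a maximal ideal containing
$\mathfrak q$. Let $E$ be a valuation ring dominating the corresponding
localization of $A_0/\mathfrak q$. It is an extension of the valuation ring
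$\ZZ_{(p)}$. By \cite[Theorem 6.5.8]{GR}, the complex $\LL_{E/\ZZ_{(p)}}$ has
no homology above degree $1$, and its $H_1$ is torsion-free. Over a valuation
ring, torsion-free modules are flat and every module has flat dimension at
most $1$. So $E$ is quasi-lci over $\ZZ$.

In both of these cases, $E$ is an $\MU$-algebra through $\MU\to\ZZ$.

Now let $h\ge1$. The chromatic Nullstellensatz \cite[Theorem D]{BSY} says that
every nonzero $T(h)$-local commutative ring spectrum maps to the height $h$
Lubin--Tate theory of some algebraically closed field $L$. Apply it to
$L_{T(h)}(A\otimes\MU)$, which is nonzero, and let $E$ be the connective cover
of the resulting Lubin--Tate theory. Then $E$ receives maps from both $A$ and
$\MU$.

The description of $E_*$ is Lubin--Tate theory. In particular,
$E_0\cong W(L)[[u_1,\dots,u_{h-1}]]$. This ring is flat over $\ZZ_{(p)}$ with
geometrically regular fibers, so by Popescu's theorem \cite{Pop} it is a
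filtered colimit of smooth $\ZZ_{(p)}$-algebras. Hence $E_*$ is quasi-lci over
$\ZZ$.
\end{proof}

The following two examples motivate the proof of the lower bound.

\begin{example}
Take $E=\FF_p$, and let $B$ be as in Theorem~\ref{thm.even}. Every $v_j$
vanishes in $B$. The determinant $\delta$ of the matrix
$(\sigma_i^2v_j)_{1\le i\le n,\ 0\le j<n}$ is not nilpotent, because the Moore
determinant $\det(\mu_i^{p^j})$ is nonzero. By \eqref{eq.sigma}, the classes
$v_0,\dots,v_{n-1}$ form a regular sequence in $\pi_*(B[\delta^{-1}])^{h\TT^n}$
that generates the proper ideal $(t)$. So this ring has height at least $n-1$.
\end{example}

\begin{example}
Take $h\ge2$. Then $v_1=u_1u^{p-1}$ and $v_2$ is divisible by $u^{p-1}$. So
$v_2$ is a zerodivisor in $E_*/(p,v_1)$, and the previous argument breaks
down. Indeed, every $v_j$ vanishes on the locus $p=u=t_1=\dots=t_n=0$, and we
must find a point of height $h+n$ away from this locus. We will find one where
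each $t_i$ has the same order of magnitude as $v_h=cu^{p^h-1}$. This dictates
the weights used below.
\end{example}

\subsection{The lower bound}\label{ssec.lower}

\begin{theorem}\label{thm.lower}
Let $A$ and $h$ be as in Lemma~\ref{lem.test}, and let $n\ge1$. Then
\[
K(h+n)\otimes(\Lambda_nA)^{\tau\TT^n}\ne0 .
\]
\end{theorem}

\begin{proof}
Put $m=h+n$. Choose $A\to E$ as in Lemma~\ref{lem.test}, and then $S\to E\to B$
as in Theorem~\ref{thm.even}. By the universal property of $\Lambda_n$, the
composite $A\to B$ extends to an equivariant map $\Lambda_nA\to B$. So it
suffices to show that $B^{\tau\TT^n}$ is not $K(m)$-acyclic.

Put $F=B^{h\TT^n}$. By Observation~\ref{obs.even} and Lemma~\ref{lem.module},
it suffices to construct a nonzero $F$-module on whose homotopy groups
\begin{itemize}
\item the classes $v_0,\dots,v_{m-1}$ act by zero, and
\item the class $v_m$ and the Euler classes $e_\chi$, for $\chi\ne0$, act
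invertibly.
\end{itemize}
We obtain this module from Proposition~\ref{prop.rees}.

\medskip\noindent\emph{Step 1: weights.}
We choose elements of $S_*$ as follows.
\begin{itemize}
\item If $h\ge1$, lift the elements $u_0,\dots,u_{h-1},u,c$ of $E_*$ to $S_*$,
keeping their names and taking $u_0=p$. Put $N=p^h-1$.
\item If $h=0$, put $u=p$, $c=1$ and $N=1$. There are no elements $u_j$.
\item If $h=-1$, put $N=1$. There are no elements $u_j$ or $u$.
\end{itemize}
Since $F_*/(t)=B_*$ is flat over $E_*$, the sequence
\[
t_1,\dots,t_n,\ u_0,\dots,u_{h-1},\ u
\]
is regular in $F_*$. Let $D$ be the quotient. It is an $\FF_p$-algebra, and it
surjects onto $B_*\otimes_{E_*}L$. Every element of $\MU_*$ of positive degree
maps to zero in $D$. Assign the positive weights
\[
w(t_i)=N,\qquad w(u_j)=p^h-p^j,\qquad w(u)=1,
\]
and write $T_i$, $U_j$, $U$ for the corresponding polynomial variables over
$D$.

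\medskip\noindent\emph{Step 2: leading forms.}
For $0\le j\le m$ we can write $v_j=r_j+x_j$ in $S_*$, where $x_j\in J$ and
\[
r_j=\begin{cases}
u_ju^{p^j-1}&\text{if }j<h,\\
cu^N&\text{if }j=h,\\
\text{a multiple of }u^{p^j-1}&\text{if }j>h\ge1,\\
0&\text{if }j>h\text{ and }h\le0 .
\end{cases}
\]
We have $r_j\in\mm^2$ whenever $j>h$, and also when $j=h\ge2$. So
Theorem~\ref{thm.even}(2) applies to these $x_j$.

Let $a_j=(\sigma_1^2x_j,\dots,\sigma_n^2x_j)\in D^n$. For a vector
$\ell\in D^n$, write $\ell(T)=\sum_i\ell_iT_i$. By \eqref{eq.sigma}, each
$v_j$ with $0\le j\le m$ has a leading form in weight $N$, namely
\[
f_j=\begin{cases}
U_jU^{p^j-1}+a_j(T)&\text{if }j<h,\\
cU^N+a_h(T)&\text{if }j=h,\\
a_j(T)&\text{if }j>h .
\end{cases}
\]
Likewise, $e_\chi$ has leading form $\chi(T)$ in weight $N$.

\medskip\noindent\emph{Step 3: determinants.}
For $\ell\in D^n$, write
\[
[\ell]=\det(a_{h+1},\dots,a_{m-1},\ell)\in D .
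\]
Let $\delta$ be the product of the following homogeneous elements:
\begin{itemize}
\item the determinant $[a_m]$;
\item the determinants $[\chi]$, for all nonzero $\chi\in\FF_p^n$;
\item the determinant $[a_h]$, if $h\ge2$.
\end{itemize}

Substitute $c_j\mu_i^{p^j}$ for $\sigma_i^2x_j$ in each factor. Up to nonzero
scalars, $[a_m]$ and $[a_h]$ become determinants $\det(\mu_i^{p^j})$ in which
$j$ runs over $n$ distinct values. These are nonzero, because the $n!$
monomials in their expansions are distinct. The determinant $[\chi]$ becomes a
nontrivial linear combination of $n$ nonzero minors of the same kind. These
minors have no monomials in common, so the combination is nonzero.

Theorem~\ref{thm.even}(2) now shows that $\delta$ is not nilpotent in $D$.

\medskip\noindent\emph{Step 4: regularity.}
Put $g=\delta f_m$. We claim that the sequence
\[
f_{h+1},\dots,f_{m-1},\quad f_h,\quad f_0,\dots,f_{h-1}
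\]
is regular in $D[T_i,U_j,U][g^{-1}]$, with nonzero quotient $D'$. Here $f_h$
is omitted if $h=-1$.

Since $[a_m]$ is invertible, the forms $f_{h+1},\dots,f_m$ are a basis for the
linear forms in $T_1,\dots,T_n$ over $D[\delta^{-1}]$. So
$f_{h+1},\dots,f_{m-1}$ is regular. The quotient is a polynomial ring, in the
variables $U_j$ and $U$, over the nonzero ring $D[\delta^{-1}][f_m^{\pm1}]$.
In this quotient, Cramer's rule gives
\[
\ell(T)=\frac{[\ell]}{[a_m]}\,f_m .
\]
Thus $\chi(T)$ is a unit for every $\chi\in\ZZ^n\setminus p\ZZ^n$, and
$a_h(T)$ is a unit if $h\ge2$.

Next, $f_h$ is a polynomial of positive degree in $U$ with unit leading
coefficient. So it is a nonzerodivisor, and the quotient by it is nonzero. If
$h\ge2$, then $U$ is a unit in this quotient, because $cU^N=-a_h(T)$.

Finally, for $j<h$ the form $f_j$ is linear in $U_j$ with coefficient
$U^{p^j-1}$. This coefficient is a unit: we have just seen this for $h\ge2$,
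and for $h=1$ we have $j=0$. So $f_0,\dots,f_{h-1}$ successively eliminate
$U_0,\dots,U_{h-1}$. This proves the claim.

\medskip\noindent\emph{Step 5: the module.}
Apply Proposition~\ref{prop.rees} to $v_0,\dots,v_{m-1}$, in the order of
Step~4. We obtain $O$, $\lambda$ and a nonzero $F$-module $M$ with
$\pi_*M=O[\lambda^{-1}]$. The classes $v_0,\dots,v_{m-1}$ vanish in $O$. By
Step~4 and Observation~\ref{obs.units}, the image of $v_m$ is $\lambda^N$
times a unit. So is the image of $e_\chi$ for every $\chi\notin p\ZZ^n$.

It remains to treat the characters divisible by $p$. Suppose that the image of
$z=e_\chi$ is $\lambda^a$ times a unit, with $a\ge N$. By \eqref{eq.pseries},
we have
\[
e_{p\chi}=[p](z)=v_mz^{p^m}+b\,z^{p^m+1}+b'\,z^{p^m+2}
\]
in $O$, for some $b\in\MU_{2p^m}$ and $b'\in F_*$. The first term is
$\lambda^{N+ap^m}$ times a unit. The element $b$ maps to zero in $D$, so its
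image in $O$ is divisible by $\lambda$. Since $a\ge N$, the last two terms are
therefore divisible by $\lambda^{N+ap^m+1}$. Hence $e_{p\chi}$ is
$\lambda^{N+ap^m}$ times a unit.

By induction on the power of $p$ dividing $\chi$, every $e_\chi$ with
$\chi\ne0$ is invertible in $O[\lambda^{-1}]$. So $M$ has all the required
properties.
\end{proof}

\subsection{Consequences}\label{ssec.cons}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The ring map $(\Lambda_nA)^{h\TT^n}\to(\Lambda_nA)^{\tau\TT^n}$ gives the
middle inequality in
\[
\hgt(A)+n\le\hgt\big((\Lambda_nA)^{\tau\TT^n}\big)
\le\hgt\big((\Lambda_nA)^{h\TT^n}\big)\le\hgt(A)+n .
\]
The last inequality is Proposition~\ref{prop.upper}. The first is
Theorem~\ref{thm.lower} with $h=\hgt(A)$. If the height of $A$ is infinite, we
apply that theorem to arbitrarily large $h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
By Theorem~\ref{thm.lower}, the ring $(\Lambda_nA)^{h\TT^n}$ is not
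$K(h+n)$-acyclic. Neither is its $p$-completion. This is automatic if
$h+n\ge1$. If $h+n=0$, then $p$ is nilpotent in $A_0$, and the ring is already
$p$-complete.

By construction \cite{BCD,CDD}, $\TF^{(n)}(A)$ is the limit of the genuine
fixed points of $\Lambda_nA$ along the inclusions of fixed points, and
$\TC^{(n)}(A)$ maps to it. So there are ring maps
\[
\TC^{(n)}(A)\longrightarrow\TF^{(n)}(A)\longrightarrow
\lim_k\,(\Lambda_nA)^{h(C_{p^k})^n}.
\]
After $p$-completion, the last term agrees with $(\Lambda_nA)^{h\TT^n}$. This
proves (1).

For (2), the iterated trace preserves the unit, which is nonzero in the
$K(h+n)$-homology of the target. A commutative ring spectrum through which the
trace factors has height at least that of the target and at most that of the
source. Both heights equal $h+n$, by Theorem~\ref{thmA} and
Proposition~\ref{prop.upper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
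We first show that homotopy fixed points for a finite abelian group do not
change the height of a commutative ring spectrum $R$. By induction it suffices
to treat a group $C_\ell$ of prime order.

The ring map $R^{hC_\ell}\to R$ gives one inequality. For the other, suppose
that $R$ is $K(m)$-acyclic. Then so is $R_{hC_\ell}$. The Tate diagonal
\cite[\S III.1]{NS} and the equivariant multiplication map
$(r_g)\mapsto\prod_g g\,r_g$ give a ring map
\[
R\longrightarrow(R^{\otimes\ell})^{tC_\ell}\longrightarrow R^{tC_\ell}.
\]
So $R^{tC_\ell}$ is $K(m)$-acyclic too. By the norm cofiber sequence, so is
$R^{hC_\ell}$.

We may therefore replace $H$ by its identity component, a torus of dimension
$d$. Choose a splitting $\TT^n\cong H\times\TT^{n-d}$. Then
$\Lambda_nA\simeq\Lambda_dA'$ equivariantly for $H$, where
$A'=\Lambda_{n-d}A$. There are ring maps $A\to A'\to A$, so
$\hgt(A')=\hgt(A)$. This settles the case $d=0$.

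For $d\ge1$, the upper bound is Proposition~\ref{prop.upper} applied to $A'$.
The lower bound follows from Theorem~\ref{thmA} and the ring map
$(\Lambda_dA')^{hH}\to(\Lambda_dA)^{hH}$.
\end{proof}

\end{document}
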